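\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dr}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{crl}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Nonexistence for the Vlasov--Benney equation]{Nonexistence of global weak solutions to the one-dimensional Vlasov--Benney equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Vlasov--Benney equation is the Vlasov equation in which the force is minus the gradient of the density. We prove that, in one space dimension, it has no global weak solution in general, even for analytic and Penrose stable data: a sufficiently cold solution cannot outlive the breaking time of the shallow water equations by more than a prescribed amount. For a generic datum of finite energy, and for some H\"older continuous data, there is no weak solution on any time interval. We show that every weak solution obeys Benney's conservation laws, and that these laws contain nonnegative densities which vanish only on Dirac masses in velocity.
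\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The model studied here goes back to the work of Benney \cite{Benney} on long waves in a fluid with vorticity, and to its kinetic reformulation by Zakharov \cite{Zakharov}. It also arises in plasma physics, as the formal limit of the Vlasov--Poisson system for ions (with linearized electron density) when the Debye length tends to zero, see \cite{HK} and the survey \cite{GPI}. The unknown is a distribution function $f(t,x,v)\geqslant 0$, where $x$ belongs to the circle $\T=\R/\mathbf{Z}$ and $v\in\R$. It solves the \emph{Vlasov--Benney} (or Vlasov--Dirac--Benney) equation
\begin{equation}\label{VB}
\dr_t f+v\,\dr_x f-\dr_x\rho\;\dr_v f=0,\qquad \rho(t,x)=\int_\R f(t,x,v)\dd v .
\end{equation}

The force is one derivative less regular than $f$, and the Cauchy theory is delicate. Solutions exist for a short time if the datum is analytic \cite{JN}, if it has a single bump in velocity \cite{BB}, or more generally if it is smooth and satisfies a Penrose stability condition, by a theorem of Han-Kwan and Rousset \cite{HKR}. Near unstable profiles, solutions cannot depend on the data in a H\"older continuous way in Sobolev spaces \cite{HKN,Baradat}, see also \cite{BN}. None of these results decides whether \emph{weak} solutions exist. For the Vlasov--Poisson system, global weak solutions have been available since Arsen'ev \cite{Arsenev}, and in dimension one the datum may even be a measure \cite{ZM}. Equation \eqref{VB} formally conserves all the $L^p$ norms and a positive energy, but these bounds give no control on the force. As far as we know, the existence of global weak solutions has remained an open problem, even for smooth stable data. We answer it in the negative.

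\bigskip

A \emph{monokinetic} distribution $f=r(t,x)\,\delta_{v=u(t,x)}$, with $r>0$ and $u$ smooth, solves \eqref{VB} exactly when $(r,u)$ solves the shallow water system
\begin{equation}\label{SW}
\dr_t r+\dr_x(ru)=0,\qquad \dr_t u+u\,\dr_x u+\dr_x r=0 .
\end{equation}
Every nonconstant periodic solution of \eqref{SW} breaks at some finite time $T^*$. For a Vlasov equation such an event is usually harmless: the graph of $u$ folds over, several streams appear, and the kinetic solution goes on (see the discussion in \cite{BEH}). Our results show that this does not happen for \eqref{VB}. Informally, they read as follows.

\begin{theo*}
Let $(r_0,u_0)$ be smooth and nonconstant, with $r_0>0$ and breaking time $T^*$, and let $T>T^*$. If $f_0$ is close enough to $r_0\,\delta_{v=u_0}$ in the sense of the energy, then \eqref{VB} has no weak solution on $[0,T)$ with datum $f_0$.
\end{theo*}

\begin{theo*}
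For a generic datum of finite energy, \eqref{VB} has no weak solution on any time interval. The same holds for some compactly supported datum which is H\"older continuous with every exponent smaller than $1$.
\end{theo*}

\noindent The exact statements are Theorems \ref{thm_global} and \ref{thm_local}. The first one applies for instance to the local Maxwellians
\[
f_0(x,v)=\frac{r_0(x)}{\sqrt{2\pi\theta}}\exp\Big(-\frac{(v-u_0(x))^2}{2\theta}\Big)
\]
of small temperature $\theta$. They are Penrose stable, so that they launch a smooth solution by \cite{HKR}, and they are analytic if $r_0$ and $u_0$ are. Our weak solutions may be measures in $v$, their force is merely an integrable function, and they are not required to be renormalized or to satisfy an energy inequality. On the other hand, the argument is one-dimensional and says nothing about higher dimensions.

\bigskip

The proof starts from the integrable structure of the equation \cite{Benney,KM,Zakharov,Gibbons}. For $z$ in the upper half-plane, consider the Lax function
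\[
\Lambda(t,x,z)=z+\int_\R\frac{f(t,x,v)}{z-v}\dd v .
\]
It satisfies $(\dr_t+z\dr_x)\Lambda=\dr_x\rho\,\dr_z\Lambda$. If everything is smooth, the root $Z=Z(t,x,\lambda)$ of $\Lambda=\lambda$ therefore satisfies
\begin{equation}\label{CL}
\dr_t Z+\dr_x\Big(\frac{Z^2}{2}+\rho\Big)=0 .
\end{equation}
This is classical, and Benney's polynomial conservation laws are obtained by expanding \eqref{CL} at $\lambda=\infty$. Our first step is to show that \eqref{CL} holds for \emph{all} weak solutions. The reason is that $\dr_t+z\dr_x$ has constant coefficients, so that the chain rule for holomorphic functions is available without any regularity, and $Z$ can then be recovered by a contour integral.

The second step is to use \eqref{CL} for real $\lambda$. The map $\lambda\mapsto Z$ is known in free probability as the subordination function of the free convolution with a semicircle law, and was studied by Biane \cite{Biane}. It provides two families of \emph{nonnegative} conserved densities:
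\[
m_\lambda=\Im Z(\lambda),\qquad w_{\lambda_1,\lambda_2}=\Re\big(Z(\lambda_2)-Z(\lambda_1)\big)-\frac{\lambda_2-\lambda_1}{2}\quad(\lambda_1<\lambda_2).
\]
The second one is the deficit in a Cauchy--Schwarz inequality, and it can vanish only if $f(t,x,\cdot)$ is a Dirac mass. Its conservation thus forbids the creation of new streams. The first one forbids shocks. Indeed, in a compression wave the density $m_{\lambda'}$ overtakes $m_\lambda$ at a definite rate when $\lambda'>\lambda$, while only a limited amount of $m_\lambda$ is available in front of it. A compactness argument extends this contradiction to all data which are almost monokinetic.

\bigskip

Section \ref{sec_prelim} collects the facts we need about $Z$ and about the system \eqref{SW}, defines the solutions and states the theorems. In Section \ref{sec_weak} we prove \eqref{CL} for weak solutions and draw its first consequences. Section \ref{sec_limit} contains the bound on the lifespan and the proof of the first theorem. The second theorem is deduced in Section \ref{sec_local}.

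\section{Notations, preliminary results and notions of solution}\label{sec_prelim}

We write $\HH=\{\Im z>0\}$, and $\M$ for the set of finite nonnegative measures on $\R$. Vague (resp.\ narrow) convergence is convergence against continuous functions which vanish at infinity (resp.\ are bounded). Functions on $\T$ are identified with periodic functions on $\R$.

\subsection{The Lax function and its inverse}

For $\sigma\in\M$ and $z\in\HH$ we set
\[
G_\sigma(z)=\int_\R\frac{\sigma(\mathrm{d}v)}{z-v},\qquad \Lambda_\sigma(z)=z+G_\sigma(z).
\]
The mass of $\sigma$ is denoted by $\rho$. Note that $\Im G_\sigma\leqslant0$ and $|G_\sigma(z)|\leqslant\rho/\Im z$. The content of this subsection is essentially known, see \cite{Biane}. We give the proofs because we need uniformity in $\sigma$.

\begin{lm}\label{lm_Z}
For $\lambda\in\HH$, the equation $\Lambda_\sigma(z)=\lambda$ has a unique root $Z=Z_\sigma(\lambda)$ in $\HH$, and this root is simple. The function $Z_\sigma$ is holomorphic and extends continuously to $\overline\HH$. For every $\lambda\in\overline\HH$,
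\begin{equation}\label{Zbounds}
\Im Z\geqslant\Im\lambda,\qquad |Z-\lambda|\leqslant\sqrt\rho,\qquad \int\frac{\sigma(\mathrm{d}v)}{|Z-v|^2}\leqslant1,\qquad \lambda=Z+\int\frac{\sigma(\mathrm{d}v)}{Z-v}.
\end{equation}
If $\sigma_n\to\sigma$ vaguely with bounded masses, then $Z_{\sigma_n}(\lambda)\to Z_\sigma(\lambda)$ for every $\lambda\in\overline\HH$.
\end{lm}

\begin{proof}
Let $\lambda\in\HH$. The map $z\mapsto\lambda-G_\sigma(z)$ sends the compact convex set $\{\Im z\geqslant\Im\lambda,\ |z-\lambda|\leqslant\rho/\Im\lambda\}$ into itself, so a root exists. Any root $Z\in\HH$ satisfies $\Im\lambda=(1-D)\Im Z$, where $D=\int|Z-v|^{-2}\sigma(\mathrm{d}v)$. Hence $D<1$, and \eqref{Zbounds} follows with the Cauchy--Schwarz inequality. If $Z_1,Z_2$ are roots for $\lambda_1,\lambda_2$, then
\begin{equation}\label{diff}
\lambda_2-\lambda_1=(Z_2-Z_1)(1-P),\qquad P=\int\frac{\sigma(\mathrm{d}v)}{(Z_1-v)(Z_2-v)} .
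\end{equation}
As $|P|<1$, the root is unique. If $\sigma=0$ then $Z=\lambda$. Otherwise, with $y=\Im Z$,
\[
\Re\Lambda_\sigma'(Z)=1-D+2y^2\int\frac{\sigma(\mathrm{d}v)}{|Z-v|^4}\geqslant1-D+\frac{2y^2D^2}{\rho}\geqslant\min\Big(\frac12,\frac{y^2}{2\rho}\Big).
\]
So the root is simple, $Z_\sigma$ is holomorphic, and $|Z_\sigma'|\leqslant\max(2,2\rho/y^2)$. The Schwarz--Pick lemma gives $|Z_\sigma'|\leqslant y/\Im\lambda$ as well. Together these bounds yield
\[
|Z_\sigma'(\lambda)|\leqslant2+(2\rho)^{1/3}(\Im\lambda)^{-2/3}.
\]
Thus $Z_\sigma(\lambda+i\varepsilon)$ converges as $\varepsilon\to0$, uniformly in $\lambda\in\overline\HH$ and in $\sigma$ of bounded mass. This gives the continuous extension. For real $\lambda$, the third relation in \eqref{Zbounds} follows from Fatou's lemma. The functions $v\mapsto(Z_\sigma(\lambda+i\varepsilon)-v)^{-1}$ then converge $\sigma$-a.e.\ and are bounded in $L^2(\sigma)$, so they converge in $L^1(\sigma)$, and the fourth relation holds too.

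By the uniformity just mentioned, it is enough to prove the last assertion for $\lambda\in\HH$. Since $\Lambda_{\sigma_n}\to\Lambda_\sigma$ locally uniformly in $\HH$, every limit point of the bounded sequence $Z_{\sigma_n}(\lambda)$ is a root of $\Lambda_\sigma=\lambda$ in $\HH$.
\end{proof}

\begin{lm}\label{lm_moments}
Let $\mu$ be the measure with density $\pi^{-1}\Im Z_\sigma(s)$, $s\in\R$. Then $Z_\sigma(\lambda)=\lambda-G_\mu(\lambda)$ on $\HH$, and the following holds.
\begin{enumerate}
\item The mass of $\mu$ is $\rho$, and $\int s^2\dd\mu=\int v^2\dd\sigma+\rho^2$ in $[0,+\infty]$. If this quantity is finite, then $\int s\dd\mu=\int v\dd\sigma$.
\item If $\sigma$ is supported in $[-K,K]$ and $\rho\leqslant K^2$, then $\mu$ is supported in $[-3K,3K]$.
\item If $\mu$ is supported in $[-R,R]$, then so is $\sigma$, and $\rho\leqslant R^2$.
\end{enumerate}
\end{lm}

\begin{proof}
The function $\lambda-Z_\sigma(\lambda)=G_\sigma(Z_\sigma(\lambda))$ has nonpositive imaginary part, and $iy\,G_\sigma(Z_\sigma(iy))\to\rho$ as $y\to+\infty$. It is therefore the Cauchy transform of a nonnegative measure of mass $\rho$, which is $\mu$ by Stieltjes inversion.

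We recall the Hamburger--Nevanlinna theorem \cite[Theorem 3.2.1]{Akhiezer}. If $\nu\in\M$ has finite moments $c_0,c_1,c_2$, then $G_\nu(z)=c_0/z+c_1/z^2+c_2/z^3+o(|z|^{-3})$ as $z\to\infty$ nontangentially. Conversely, such an expansion along the imaginary axis, with real coefficients, implies that $\nu$ has these moments. Now $Z_\sigma(iy)=iy-\rho/(iy)+o(1/y)$, so that $1/Z_\sigma(iy)=1/(iy)+\rho/(iy)^3+o(y^{-3})$. If $\sigma$ has a finite second moment, the identity $G_\mu=G_\sigma\circ Z_\sigma$ thus gives (1). If $\mu$ has a finite second moment, then so does $\sigma$, by the same argument applied to $G_\sigma(iy)=G_\mu(\Lambda_\sigma(iy))$, which holds for large $y$.

Under the assumption of (2), if $s$ is real and $|s|>3K$, then $|Z_\sigma(s)|>2K$ and $\int|Z_\sigma(s)-v|^{-2}\dd\sigma<1$. The imaginary part of the last relation in \eqref{Zbounds} forces $\Im Z_\sigma(s)=0$.

Under the assumption of (3), we get $\rho^2\leqslant R^2\rho$ from (1). Moreover $Z_\sigma$ extends holomorphically across $(R,+\infty)$, where it is real and satisfies $Z_\sigma'\geqslant1$ and $Z_\sigma(s)\leqslant s$. Every $v>R$ is thus the image of some $s>R$. The local inverse of $Z_\sigma$ extends $\Lambda_\sigma$ holomorphically near $v$, with real values on the real axis, so $\sigma$ vanishes near $v$. The case $v<-R$ is symmetric.
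\end{proof}

\subsection{Two families of nonnegative densities}

For real $\lambda$, and real $\lambda_1<\lambda_2$, we define the following functions of $\sigma\in\M$, where $Z_j=Z_\sigma(\lambda_j)$:
\begin{align*}
m_\lambda&=\Im Z_\sigma(\lambda), & \hat m_\lambda&=\tfrac12\Im\big(Z_\sigma(\lambda)^2\big)=m_\lambda\Re Z_\sigma(\lambda),\\
w_{\lambda_1,\lambda_2}&=\Re(Z_2-Z_1)-\tfrac12(\lambda_2-\lambda_1), & \hat w_{\lambda_1,\lambda_2}&=\tfrac12\Re(Z_2^2-Z_1^2)-\tfrac14(\lambda_2^2-\lambda_1^2).
\end{align*}
In view of \eqref{CL}, the quantities with a hat are the fluxes of those without.

To a Dirac mass $\sigma=r\delta_u$ with $r>0$ we attach the \emph{Riemann invariants}
\[
a=u-2\sqrt r,\qquad b=u+2\sqrt r .
\]
In this case $Z$ solves $(Z-\lambda)(Z-u)+r=0$. It is real for real $\lambda\notin[a,b]$, and
\begin{equation}\label{Zmono}
Z_\sigma(\lambda)=\frac{\lambda+u}{2}+\frac i2\sqrt{(b-\lambda)(\lambda-a)}\qquad\text{for }\lambda\in[a,b].
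\end{equation}
So $m_\lambda$ extends to all of $\M$ the entropy kernel of the kinetic formulation of \eqref{SW} given in \cite{LPT}. The key property of $w$ is the following one.

\begin{lm}\label{lm_rigid}
We have $w_{\lambda_1,\lambda_2}(\sigma)\geqslant0$. Equality holds if and only if $\sigma$ is a nonzero Dirac mass whose Riemann invariants satisfy $a\leqslant\lambda_1<\lambda_2\leqslant b$.
\end{lm}

\begin{proof}
By \eqref{Zbounds}, the identity \eqref{diff} holds for real $\lambda_1,\lambda_2$, with $|P|\leqslant1$. Hence $Z_1\neq Z_2$, $P\neq1$, and
\[
w_{\lambda_1,\lambda_2}=(\lambda_2-\lambda_1)\Big(\Re\frac1{1-P}-\frac12\Big)=(\lambda_2-\lambda_1)\,\frac{1-|P|^2}{2\,|1-P|^2}\geqslant0 .
\]
Assume that $|P|=1$. Then $\int|Z_j-v|^{-2}\dd\sigma=1$ for $j=1,2$, and by the equality case of the Cauchy--Schwarz inequality, $(\overline{Z_2}-v)/(Z_1-v)$ is constant $\sigma$-a.e. As $Z_1,Z_2$ are distinct points of $\overline\HH$, we have $\overline{Z_2}\neq Z_1$, so this function of $v$ is injective. Therefore $\sigma=r\delta_u$ with $r=|Z_j-u|^2>0$. The last relation in \eqref{Zbounds} becomes $\lambda_j-u=2\Re(Z_j-u)$, whence $\lambda_j\in[a,b]$. The converse is read from \eqref{Zmono}.
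\end{proof}

\begin{lm}\label{lm_speed}
Assume that $m_s(\sigma)=0$ for all $|s|>R$. Then, for parameters in $[-R,R]$,
\[
|\hat m_\lambda(\sigma)|\leqslant2R\,m_\lambda(\sigma),\qquad|\hat w_{\lambda_1,\lambda_2}(\sigma)|\leqslant2R\,w_{\lambda_1,\lambda_2}(\sigma).
\]
\end{lm}

\begin{proof}
By Lemma \ref{lm_moments}, $\sigma$ is supported in $[-R,R]$ and $\rho\leqslant R^2$. The first bound follows from \eqref{Zbounds}. For the second, take $\lambda$ with $|\Re\lambda|\leqslant R$ and $0<\Im\lambda\leqslant1$. The function $1/(\Lambda_\sigma-\lambda)$ has a single pole in $\HH$, at $Z=Z_\sigma(\lambda)$, with residue $Z'=Z_\sigma'(\lambda)$. It is bounded near the real axis and equals $1/z+\lambda/z^2+O(|z|^{-3})$ at infinity. The imaginary part $k(v)$ of its boundary values, which exist a.e., is nonnegative because $\Im\Lambda_\sigma(v+i0)\leqslant0$. We integrate this function, and its product with $z$, along the boundary of a large half-disc, and take imaginary parts:
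\[
\Re Z'-\frac12=\frac1{2\pi}\int_\R k(v)\dd v,\qquad\Re\Big(ZZ'-\frac\lambda2\Big)=\frac1{2\pi}\lim_{L\to+\infty}\int_{-L}^Lv\,k(v)\dd v .
\]
For $|v|\geqslant2R$, the number $\Lambda_\sigma(v)$ is real and $|v|\leqslant|\Lambda_\sigma(v)|\leqslant|v|+R$. So $k(v)=\Im\lambda\,(v^{-2}+O(|v|^{-3}))$ there, with a constant depending only on $R$. It follows that
\[
\Big|\Re\Big(ZZ'-\frac\lambda2\Big)\Big|\leqslant2R\Big(\Re Z'-\frac12\Big)+C_R\Im\lambda .
\]
We conclude by integrating over the segment $[\lambda_1,\lambda_2]+i\varepsilon$ and letting $\varepsilon\to0$.
\end{proof}

\subsection{Breaking in the shallow water system}

Let $(r_0,u_0)\in C^\infty(\T)^2$ with $r_0>0$. We denote by $(r,u)$ the maximal smooth solution of \eqref{SW} with $r>0$, by $[0,T^*)$ its interval of existence, and by $a,b$ its Riemann invariants. The solution can be continued as long as it stays in a compact subset of $\{r>0\}$ and its gradient stays bounded \cite{Majda}. The next lemma rests on the Riccati equations of Lax \cite{Lax} and on a lower bound for the density as in \cite{CPZ}.

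\begin{lm}\label{lm_SW}
If $(r_0,u_0)$ is not constant, then $T^*<+\infty$, and there exist $K,d,\ell>0$ such that:
\begin{enumerate}
\item $|u|\leqslant K$ and $r\leqslant K^2$ on $[0,T^*)\times\T$;
\item $\min_Ib(t,\cdot)-\max_Ia(t,\cdot)\geqslant d$ for every $t\in[T^*/2,T^*)$ and every compact interval $I$ of length $2\ell$;
\item $\min_{x}\min(\dr_xa,\dr_xb)(t,x)\to-\infty$ as $t\to T^*$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $D_\pm=\dr_t+(u\pm\sqrt r)\dr_x$. The system reads $D_+b=D_-a=0$, which gives (1). With $p_+=\dr_xb/\sqrt{b-a}$ and $p_-=\dr_xa/\sqrt{b-a}$, a direct computation gives
\[
D_\pm p_\pm=-\tfrac34\sqrt{b-a}\;p_\pm^2,\qquad D_+(b-a)^{-1/2}=\tfrac14p_- .
\]
Hence $p_\pm$ are bounded from above, and $\sqrt{b-a}\geqslant c/(1+t)$ for some $c>0$. By periodicity, one of $p_\pm$ is negative somewhere at $t=0$. Since $c/(1+t)$ is not integrable, the Riccati equation forces $T^*<+\infty$. In particular $r\geqslant r_*$ for some $r_*>0$. The minimum over $x$ of $\min(p_+,p_-)$ is nonincreasing in time, and it cannot stay bounded by the continuation criterion. This proves (3).

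For (2), we bound $b(t,x')-a(t,x)$ from below when $|x-x'|\leqslant2\ell$. If $x'\leqslant x$, it is at least $4\sqrt{r_*}-C\ell$, because $\dr_xb$ is bounded from above. If $x<x'$, we follow backward in time the $D_-$ characteristic through $(t,x)$ and the $D_+$ characteristic through $(t,x')$. The time derivative of the integral of $r$ between them is the sum of the values of $r^{3/2}$ on the two curves, hence at least $2r_*^{3/2}$. If $2\ell K^2<r_*^{3/2}T^*$, the curves therefore meet at a positive time. Then $b(t,x')-a(t,x)$ is the value of $b-a$ at the meeting point, which is at least $4\sqrt{r_*}$. So (2) holds with $d=2\sqrt{r_*}$ and $\ell$ small.
\end{proof}

\subsection{Statement of the Cauchy problem}

A \emph{datum} is a Borel map $f_0:\T\to\M$ whose mass $\rho_0(x)$ is integrable. Its energy, and its modulated energy with respect to a pair of functions $(r,u)$, are
\[
E(f_0)=\frac12\int_\T\Big(\int v^2f_0(x,\mathrm{d}v)+\rho_0^2\Big)\dd x,\qquad
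H(f_0\,|\,r,u)=\frac12\int_\T\Big(\int(v-u)^2f_0(x,\mathrm{d}v)+(\rho_0-r)^2\Big)\dd x .
\]
We say that $f_0$ is \emph{of size $K$} if, for a.e.\ $x$, the measure $f_0(x)$ is supported in $[-K,K]$ and $\rho_0(x)\leqslant K^2$. In the next two definitions, $f:(0,T)\times\T\to\M$ is a Borel map whose mass $\rho$ belongs to $L^1_{\mathrm{loc}}([0,T)\times\T)$.

\begin{defi}\label{def_weak}
The map $f$ is a \emph{weak solution} on $[0,T)$ with datum $f_0$ if
\begin{equation}\label{integrability}
\dr_x\rho\quad\text{and}\quad\dr_x\rho\int\frac{f(t,x,\mathrm{d}v)}{1+v^2}\quad\text{belong to }L^1_{\mathrm{loc}}([0,T)\times\T),
\end{equation}
and if, for every $\varphi\in C^\infty_c([0,T)\times\T\times\R)$,
\[
\iiint\big(\dr_t\varphi+v\,\dr_x\varphi-\dr_x\rho\,\dr_v\varphi\big)f(t,x,\mathrm{d}v)\dd x\dd t+\iint\varphi(0,x,v)f_0(x,\mathrm{d}v)\dd x=0 .
\]
\end{defi}

\noindent Condition \eqref{integrability} gives a meaning to the nonlinear term. It holds if $f\in L^p$ and $\dr_x\rho\in L^{p'}$ for some $p\in[1,\infty]$, in particular if $f$ is bounded and the force is integrable. It also holds for any $f$ such that $\rho\in L^2_tW^{1,1}_x$.

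A conservation law $\dr_t\eta+\dr_x\hat\eta=0$ with initial value $\eta_0$ will always mean that $\iint(\eta\,\dr_t\varphi+\hat\eta\,\dr_x\varphi)+\int\eta_0\,\varphi(0,\cdot)=0$ for all $\varphi\in C_c^\infty([0,T)\times\T)$, and similarly in the presence of a source term. When $\eta$ is a function of $f$, the initial value is the same function of $f_0$.

\begin{defi}\label{def_cons}
The map $f$ is a \emph{conservative solution} on $[0,T)$ with datum $f_0$ if $Z=Z_{f(t,x)}(\lambda)$ satisfies \eqref{CL} for every $\lambda\in\HH$.
\end{defi}

\noindent This makes sense by \eqref{Zbounds}, even if $\rho$ has jumps. We will prove in Theorem \ref{thm_cons} that every weak solution is conservative, and we rule out solutions in this larger class.

\begin{theo}\label{thm_global}
Let $(r_0,u_0)\in C^\infty(\T)^2$ be nonconstant with $r_0>0$, and let $T^*<+\infty$ be the lifespan of the smooth solution of \eqref{SW}. For every $T>T^*$ there exists $\delta>0$ such that no datum $f_0$ with $H(f_0\,|\,r_0,u_0)<\delta$ admits a weak solution, or a conservative solution, on $[0,T)$.
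\end{theo}

\noindent The time $T^*$ is optimal, since $r\delta_u$ is a weak solution on $[0,T^*)$. For the local Maxwellians of the introduction, $H=\frac\theta2\int r_0$.

To state the second result, let $\mathcal E$ be the set of nonnegative functions on $\T\times\R$ for which the norm $\|(1+v^2)f_0\|_{L^1}+\|f_0\|_{L^2_xL^1_v}$ is finite. It is a complete metric space, made of the data of finite energy which are functions.

\begin{theo}\label{thm_local}
Consider the data which admit no weak solution, and no conservative solution, on any interval $[0,T)$ with $T>0$.
\begin{enumerate}
\item They include a dense $G_\delta$ subset of $\mathcal E$.
\item They include a compactly supported function which belongs to $C^{0,\alpha}(\T\times\R)$ for every $\alpha<1$.
\end{enumerate}
\end{theo}

\section{Analysis of weak solutions}\label{sec_weak}

The force of a weak solution is far too rough to define characteristics, so the formal derivation of \eqref{CL} has to be replaced by another argument. This is the only place where Definition \ref{def_weak} is used.

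\begin{theo}\label{thm_cons}
Every weak solution is a conservative solution with the same datum.
\end{theo}

\begin{proof}
Fix $\lambda\in\HH$ and $0<y_0<\Im\lambda$. Let $L$ be the line $\R+iy_0$, oriented from left to right, and write $\Lambda(t,x,z)=\Lambda_{f(t,x)}(z)$.

Let $z\in L$. We use the test functions $\varphi(t,x)\chi(v/n)/(z-v)$, where $\chi$ is a cutoff equal to $1$ near $0$. The function $v/(z-v)$ is bounded, and the derivative of $\chi(v/n)/(z-v)$ is $O((1+v^2)^{-1})$ uniformly in $n$. By \eqref{integrability} we can let $n\to+\infty$. Since $v/(z-v)=z/(z-v)-1$, we find
\begin{equation}\label{eqLambda}
(\dr_t+z\dr_x)\Lambda=\dr_x\rho\;\dr_z\Lambda ,
\end{equation}
and the right-hand side is locally integrable.

The function $\Lambda(\cdot,\cdot,z)$ takes its values in the half-plane $\Pi=\{\Im\zeta\leqslant y_0\}$. The function $\Phi(\zeta)=\log(i(\zeta-\lambda))$ is holomorphic near $\Pi$, and $\Phi'(\zeta)=1/(\zeta-\lambda)$ is bounded on $\Pi$. Let us mollify \eqref{eqLambda} in $x$. The mollified function still takes its values in the convex set $\Pi$. It solves the same equation with a mollified right-hand side and a mollified initial value, so it is locally $W^{1,1}$ in $(t,x)$. As $\Phi$ is holomorphic, the chain rule applies to the complex vector field $\dr_t+z\dr_x$. As $\Phi'$ is bounded and continuous, we can then remove the mollification, and we obtain
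\begin{equation}\label{eqPhi}
(\dr_t+z\dr_x)\,\Phi(\Lambda)=\dr_x\rho\;\frac{\dr_z\Lambda}{\Lambda-\lambda}.
\end{equation}

Let $\varepsilon>0$ and $g(z)=(1-i\varepsilon z)^{-4}$. For $z\in L$ we have
\[
|\Phi(\Lambda)|\leqslant C(1+|z|+\rho),\qquad\Big|\frac{\dr_z\Lambda}{\Lambda-\lambda}\Big|\leqslant C+C(1+|z|^2)\int\frac{f(t,x,\mathrm{d}v)}{1+v^2}.
\]
Fubini's theorem thus allows us to multiply \eqref{eqPhi} by $g(z)$ and to integrate over $L$. We compute the resulting integrals at a fixed $(t,x)$. In $\{\Im z\geqslant y_0\}$, the functions $\Lambda-z$ and $\dr_z\Lambda$ are bounded, and $\Lambda-\lambda$ has a single zero $Z$, which is simple and lies above $L$. Let $g_0$ and $g_1$ be the primitives of $g(z)$ and $zg(z)$ which vanish at infinity. They are rational functions, without poles in $\overline\HH$, and are $O(|z|^{-2})$. An integration by parts and the residue theorem give, for $j=0,1$,
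\[
\int_Lz^jg\,\Phi(\Lambda)\dd z=-\int_Lg_j\,\frac{\dr_z\Lambda}{\Lambda-\lambda}\dd z=-2\pi i\,g_j(Z),\qquad\int_Lg\,\frac{\dr_z\Lambda}{\Lambda-\lambda}\dd z=2\pi i\,g(Z).
\]
Constants do not affect the weak formulation, so that
\[
\dr_t\big(g_0(Z)-g_0(0)\big)+\dr_x\big(g_1(Z)-g_1(0)\big)+g(Z)\,\dr_x\rho=0 .
\]
On $\overline\HH$ we have $|g|\leqslant1$, and $g\to1$ locally uniformly as $\varepsilon\to0$. The three functions of $Z$ above thus converge to $Z$, $Z^2/2$ and $1$, and are dominated by $|Z|$, $|Z|^2/2$ and $1$. Since $|Z|\leqslant|\lambda|+\sqrt\rho$, dominated convergence yields \eqref{CL}.
\end{proof}

\begin{crl}\label{crl_cons}
Let $f$ be a conservative solution with datum $f_0$.
\begin{enumerate}
\item We have $\dr_tm_\lambda(f)+\dr_x\hat m_\lambda(f)=0$ and $\dr_tw_{\lambda_1,\lambda_2}(f)+\dr_x\hat w_{\lambda_1,\lambda_2}(f)=0$ for all real parameters.
\item For a.e.\ $t$, $E(f(t))=E(f_0)$. If $f_0$ is of size $K$, then $f(t)$ is of size $3K$ for a.e.\ $t$.
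\item If $E(f_0)<+\infty$, then $j=\int vf(\mathrm{d}v)$ and $e=\int v^2f(\mathrm{d}v)$ satisfy
\begin{equation}\label{massmom}
\dr_t\rho+\dr_xj=0,\qquad\dr_tj+\dr_x\big(e+\tfrac12\rho^2\big)=0 .
\end{equation}
\item For a.e.\ $t_0$, the map $f(t_0+\cdot)$ is a conservative solution with datum $f(t_0)$.
\end{enumerate}
\end{crl}

\begin{proof}
By \eqref{Zbounds} and dominated convergence, \eqref{CL} extends to real $\lambda$. This gives (1). In particular, for a.e.\ $t$, we have $\int_\T m_\lambda(f(t))\dd x=\int_\T m_\lambda(f_0)\dd x$ for a.e.\ $\lambda$, and (2) follows from Lemma \ref{lm_moments}.

For (3), let $\mu$ be associated with $f(t,x)$ as in that lemma, and $G=G_\mu(\lambda)$. Then \eqref{CL} reads
\[
\dr_tG+\dr_x\Big(\int\frac{s\,\mu(\mathrm{d}s)}{\lambda-s}-\frac{G^2}2\Big)=0 .
\]
We take $\lambda=iy$, so that $|\lambda/(\lambda-s)|\leqslant1$. Multiplying by $\lambda$ and letting $y\to+\infty$ gives the first equation in \eqref{massmom}. We subtract it from the equation multiplied by $\lambda$, and multiply by $\lambda$ again:
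\[
\dr_t\int\frac{\lambda s\,\mu(\mathrm{d}s)}{\lambda-s}+\dr_x\Big(\int\frac{\lambda s^2\mu(\mathrm{d}s)}{\lambda-s}-\frac{(\lambda G)^2}2\Big)=0 .
\]
The limit $y\to+\infty$ is the second equation, since $\int s^2\dd\mu=e+\rho^2$. Both limits are dominated thanks to (2).

Finally, (4) holds whenever $\rho(t_0)\in L^1(\T)$ and $t_0$ is a Lebesgue point of $t\mapsto Z_{f(t,\cdot)}(\lambda)\in L^1(\T)$ for all $\lambda$ in a countable dense subset of $\HH$.
\end{proof}

The mechanism behind our results is already visible. If $f_0$ is monokinetic with $a\leqslant\lambda_1<\lambda_2\leqslant b$ everywhere, then $\int_\T w_{\lambda_1,\lambda_2}(f)\dd x=0$ for a.e.\ $t$. By Lemma \ref{lm_rigid}, every solution is then monokinetic as long as it exists.

We end this section with the modulated energy estimate, in the spirit of \cite{Brenier,HK}.

\begin{prop}\label{prop_modulated}
Let $f$ be a conservative solution on $[0,T)$ with $E(f_0)<+\infty$, and let $(r,u)$ be a smooth solution of \eqref{SW} on $[0,T^*)$. Then, for a.e.\ $t<\min(T,T^*)$,
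\[
H(f(t)\,|\,r(t),u(t))\leqslant H(f_0\,|\,r(0),u(0))\,\exp\Big(2\int_0^t\|\dr_xu(s)\|_{L^\infty}\dd s\Big).
\]
\end{prop}

\begin{proof}
We have $H=E+\int_\T\big(-ju+\rho\,(u^2/2-r)+r^2/2\big)\dd x$. By the conservation of $E$ and by \eqref{massmom}, this coincides a.e.\ with a locally absolutely continuous function of $t$, whose value at $0$ is $H(f_0\,|\,r(0),u(0))$. Using \eqref{SW}, its derivative is
\[
-\int_\T\dr_xu\,\Big(e-2ju+\rho u^2+\frac12(\rho-r)^2\Big)\dd x\leqslant2\|\dr_xu\|_{L^\infty}H .
\]
The result follows from Gr\"onwall's lemma.
\end{proof}

\section{Limit of solutions with almost monokinetic data}\label{sec_limit}

We say that data $f_0^n$ \emph{converge} to a datum $g$ if $\sup_nE(f_0^n)<+\infty$ and $f_0^n(x)\to g(x)$ narrowly for a.e.\ $x$. Both of our theorems derive from the following local bound on the lifespan.

\begin{prop}\label{prop_lifespan}
Let $g$ be a datum of size $K$. Assume that, on $I=[x_0-\ell,x_0+\ell]$, each $g(x)$ is a nonzero Dirac mass, with Riemann invariants $a_0,b_0\in C^1(I)$ such that
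\[
\bar a:=\max_Ia_0<\min_Ib_0\qquad\text{and}\qquad b_0'(x_0)<0 .
\]
Let $f_0^n$ converge to $g$, and assume that each $f_0^n$ admits a conservative solution $f^n$ on $[0,T)$, where $12KT<\ell$. Then
\begin{equation}\label{lifespan}
T\leqslant\frac4{3\,|b_0'(x_0)|}\sqrt{\frac{b_0(x_0)-a_0(x_0)}{b_0(x_0)-\bar a}} .
\end{equation}
\end{prop}

\noindent When $a_0$ is constant, the right-hand side is exactly the time at which the characteristics of \eqref{SW} issued from near $x_0$ focus.

\subsection{Level sets of the potentials}

Let $(\eta,\hat\eta)$ be a bounded solution of $\dr_t\eta+\dr_x\hat\eta=0$ with initial value $\eta_0$. Its \emph{potential} is the Lipschitz function $A$ on $[0,T]\times\R$, unique up to a constant, such that $\dr_xA=\eta$, $\dr_tA=-\hat\eta$ and $\dr_xA(0,\cdot)=\eta_0$. The level sets of $A$ will play the role of particle trajectories.

\begin{lm}\label{lm_level}
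Assume that $\eta\geqslant0$ and $|\hat\eta|\leqslant c\,\eta$.
\begin{enumerate}
\item We have $A(0,x-ct)\leqslant A(t,x)\leqslant A(0,x+ct)$. In particular, if $\eta_0=0$ on $(y_1,y_2)$, then $\eta=0$ a.e.\ in $\{y_1+ct<x<y_2-ct\}$.
\item Let $(\gamma,\hat\gamma)$ be another bounded solution, with potential $B$, and let $\kappa\in\R$. Assume that $\eta_0>0$ on a bounded interval $J=(y_1,y_2)$, and that
\[
\hat\eta\,\gamma-\eta\,\hat\gamma\geqslant\kappa\,\eta\qquad\text{a.e.\ in }\{y_1-ct<x<y_2+ct\}.
\]
Then, for a.e.\ $s\in A(0,J)$, the equations $A(0,\xi_0)=s$ and $A(T,\xi_T)=s$ have unique solutions, and $B(T,\xi_T)\geqslant B(0,\xi_0)+\kappa T$.
\end{enumerate}
\end{lm}

\begin{proof}
The first point follows from $\dr_tA+c\,\dr_xA\geqslant0\geqslant\dr_tA-c\,\dr_xA$. It shows that every $s\in A(0,J)$ is a value of $A(T,\cdot)$. As $A$ is nondecreasing in $x$, the points $\xi_0(s)$ and $\xi_T(s)$ are unique for all but countably many $s$.

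Let $\chi\geqslant0$ be continuous with compact support in $A(0,J)$. By (1), $\chi(A)$ vanishes outside $\{y_1-ct<x<y_2+ct\}$. The pair $(\chi(A)\eta,\chi(A)\hat\eta)$ solves the conservation law, since it has as potential a primitive of $\chi$ composed with $A$. Testing this law with the Lipschitz function $B$, we get
\[
\Big[\int_\R B\,\chi(A)\,\dr_xA\dd x\Big]_{t=0}^{t=T}=\int_0^T\!\!\int_\R\chi(A)\,(\hat\eta\,\gamma-\eta\,\hat\gamma)\dd x\dd t\geqslant\kappa\int_0^T\!\!\int_\R\chi(A)\,\dr_xA\dd x\dd t .
\]
After the change of variables $s=A(t,x)$, this reads
\[
\int\chi(s)\,\big(B(T,\xi_T(s))-B(0,\xi_0(s))-\kappa T\big)\dd s\geqslant0 .
\]
The conclusion follows because $\chi$ is arbitrary.
\end{proof}

\subsection{The bound on the lifespan}

\begin{proof}[Proof of Proposition \ref{prop_lifespan}]
We set $R=3K$ and $c=2R$, so that $2cT<\ell$. In this proof, a \emph{pair} $(\eta,\hat\eta)$ is one of the $(m_\lambda,\hat m_\lambda)$ or $(w_{\lambda_1,\lambda_2},\hat w_{\lambda_1,\lambda_2})$. By \eqref{Zbounds}, every pair satisfies $|\eta|\leqslant C(1+\sqrt\rho)$ and $|\hat\eta|\leqslant C(1+\rho)$.

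\emph{Step 1: passage to the limit.} By Corollary \ref{crl_cons}, the masses $\rho^n$ are bounded in $L^\infty_tL^2_x$. Let
\[
\mathcal S=\{(\sigma,p)\in\M\times[0,+\infty):\sigma(\R)\leqslant p\},
\]
with the vague topology on $\sigma$. This is a locally compact Polish space in which the sets $\{p\leqslant p_0\}$ are compact, and the pairs are continuous on it by Lemma \ref{lm_Z}. The sequence $(f^n,\rho^n)$ is tight in $\mathcal S$. Up to extraction, it generates a Young measure $(\nu_{t,x})$ \cite{Valadier}: each $\nu_{t,x}$ is a probability measure on $\mathcal S$, and $F(f^n,\rho^n)$ converges weakly in $L^1$ to $\langle F\rangle:=\int F\dd\nu_{t,x}$ whenever $F$ is continuous and $|F|\leqslant C(1+p^{3/2})$.

For every pair, $\eta(f_0^n)$ is bounded in $L^4$ and converges a.e.\ to $\eta(g)$, hence in $L^1$. Therefore
\begin{equation}\label{limitlaw}
\dr_t\langle\eta\rangle+\dr_x\langle\hat\eta\rangle=0\qquad\text{with initial value }\eta(g).
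\end{equation}
The fields $(\eta(f^n),\hat\eta(f^n))$ are divergence free in $(t,x)$ and bounded in $L^2$. As in Tartar \cite{Tartar}, the div--curl lemma gives, for any two pairs,
\begin{equation}\label{commutation}
\langle\hat\eta\rangle\langle\gamma\rangle-\langle\eta\rangle\langle\hat\gamma\rangle=\langle\hat\eta\,\gamma-\eta\,\hat\gamma\rangle\qquad\text{a.e.}
\end{equation}

\emph{Step 2: the limit is carried by Dirac masses.} For $|\lambda|>R$ we have $m_\lambda(g)=0$ by Lemma \ref{lm_moments}. Integrating \eqref{limitlaw} over $\T$ gives $\langle m_\lambda\rangle=0$ a.e. We apply this to rational $\lambda$ and use the continuity in $\lambda$: for a.e.\ $(t,x)$, $\nu_{t,x}$-a.e.\ $\sigma$ satisfies the assumption of Lemma \ref{lm_speed}, and has mass at most $R^2$. So, for every pair with parameters in $[-R,R]$, the functions $\langle\eta\rangle$ and $\langle\hat\eta\rangle$ are bounded, and $|\langle\hat\eta\rangle|\leqslant c\langle\eta\rangle$. All the parameters used below are values of $a_0$ or $b_0$, and thus lie in $[-R,R]$.

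Let $\underline b=\min_Ib_0$. By Lemma \ref{lm_rigid}, $w_{\bar a,\underline b}(g)=0$ on $I$. By Lemma \ref{lm_level}, $\langle w_{\bar a,\underline b}\rangle=0$ a.e.\ in
\[
\Delta=\{(t,x):0<t<T,\ |x-x_0|<\ell-ct\}.
\]
Using Lemma \ref{lm_rigid} again, we conclude that for a.e.\ $(t,x)\in\Delta$, the measure $\nu_{t,x}$ is carried by Dirac masses whose Riemann invariants satisfy $a\leqslant\bar a$.

\emph{Step 3: three densities.} Take $h,\varepsilon>0$ so small that $h+\varepsilon+2cT<\ell$ and that $b_0'<0$ on $[x_0-\varepsilon,x_0+h+\varepsilon]$. We set
\[
\lambda'=b_0(x_0),\qquad\lambda=b_0(x_0+h),\qquad\kappa=\tfrac14(\lambda'-\lambda)^{3/2}(\lambda-\bar a)^{1/2},
\]
so that $\bar a<\lambda<\lambda'$, and we abbreviate $m'=m_{\lambda'}$, $m=m_\lambda$ and $w=w_{\bar a,\lambda}$. We claim that, on any Dirac mass with $a\leqslant\bar a$,
\begin{equation}\label{three}
\hat m'\,m-m'\,\hat m\geqslant\kappa\,m',\qquad\hat w\,m-w\,\hat m=0,\qquad\hat w\,m'-w\,\hat m'=0 .
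\end{equation}
If $m'=0$, then $\hat m'=0$ and the inequality is trivial. Otherwise $b>\lambda'$, and \eqref{Zmono} gives $\hat m'm-m'\hat m=\frac12(\lambda'-\lambda)\,m\,m'$ together with $m\geqslant\frac12\sqrt{(\lambda'-\lambda)(\lambda-\bar a)}$. As for the equalities, either $b\geqslant\lambda$ and then $w=\hat w=0$ by \eqref{Zmono}, or $b<\lambda$ and then $m,\hat m,m',\hat m'$ all vanish. This proves the claim. By Step 2 and \eqref{commutation}, the relations \eqref{three} remain true a.e.\ in $\Delta$ when each of the six functions is replaced by its average $\langle\cdot\rangle$.

Let $A$, $B$ and $W$ be the potentials of $\langle m'\rangle$, $\langle m\rangle$ and $\langle w\rangle$. On $J_1=(x_0-\varepsilon,x_0)$ we have $b_0>\lambda'$, so $m'(g)>0$. On $J_2=(x_0+h,x_0+h+\varepsilon)$ we have $b_0<\lambda$, so $w(g)>0$ by Lemma \ref{lm_rigid}. The regions which Lemma \ref{lm_level}(2) associates with these intervals lie in $\Delta$. We apply it to the level sets of $A$ issued from $J_1$, and find $\xi_0\in J_1$ and $\xi_T\in\R$ such that
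\[
A(T,\xi_T)=A(0,\xi_0),\qquad B(T,\xi_T)\geqslant B(0,\xi_0)+\kappa T .
\]
We then apply it to the level sets of $W$ issued from $J_2$, with the constant $0$ and with each of $\pm A$, $\pm B$ as second potential. This gives $\zeta_0\in J_2$ and $\zeta_T\in\R$ such that
\[
A(T,\zeta_T)=A(0,\zeta_0),\qquad B(T,\zeta_T)=B(0,\zeta_0).
\]
Both $A$ and $B$ are nondecreasing in $x$, and $A(0,\xi_0)<A(0,x_0)\leqslant A(0,\zeta_0)$. Hence $A(T,\xi_T)<A(T,\zeta_T)$, so that $\xi_T<\zeta_T$ and $B(T,\xi_T)\leqslant B(T,\zeta_T)$. It follows that
\[
\kappa T\leqslant B(0,\zeta_0)-B(0,\xi_0)\leqslant\int_{x_0-\varepsilon}^{x_0+h+\varepsilon}m_\lambda(g(x))\dd x .
\]
Letting $\varepsilon\to0$ and using \eqref{Zmono}, we obtain
\[
\frac T4(\lambda'-\lambda)^{3/2}(\lambda-\bar a)^{1/2}\leqslant\frac12\int_{x_0}^{x_0+h}\sqrt{(b_0(x)-\lambda)(\lambda-a_0(x))}\dd x .
\]
Let $k=|b_0'(x_0)|$. As $h\to0$, the left-hand side is equivalent to $\frac14T(kh)^{3/2}(b_0(x_0)-\bar a)^{1/2}$, and the right-hand side to $\frac13k^{1/2}h^{3/2}(b_0(x_0)-a_0(x_0))^{1/2}$. This proves \eqref{lifespan}.
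\end{proof}

\subsection{From the local bound to the breaking time}

\begin{proof}[Proof of Theorem \ref{thm_global}]
By Theorem \ref{thm_cons}, it is enough to consider conservative solutions. If the statement fails, there exist $T>T^*$ and conservative solutions $f^n$ on $[0,T)$ with $H(f_0^n\,|\,r_0,u_0)\to0$. Their energies are bounded. Let $K,d,\ell$ be given by Lemma \ref{lm_SW}, and let $\tau=\min(T-T^*,\ell/(13K))$.

By the third point of that lemma, for every $t_0\in[T^*/2,T^*)$ close enough to $T^*$ there exists $x_0$ such that
\begin{equation}\label{steep}
\min(\dr_xa,\dr_xb)(t_0,x_0)<-\frac4{3\tau}\sqrt{\frac{4K}d} .
\end{equation}
We choose such a $t_0$ outside the null sets which appear, for each $n$, in Corollary \ref{crl_cons} and Proposition \ref{prop_modulated}. The reflection $(x,v)\mapsto(-x,-v)$ preserves conservative solutions, since it replaces $Z(\lambda)$ with $-\overline{Z(-\bar\lambda)}$. It exchanges $\dr_xa$ and $\dr_xb$. We may therefore assume that the minimum in \eqref{steep} is $\dr_xb(t_0,x_0)$.

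Proposition \ref{prop_modulated} gives $H(f^n(t_0)\,|\,r(t_0),u(t_0))\to0$. Up to extraction, for a.e.\ $x$, we have $\rho^n(t_0,x)\to r(t_0,x)$ and $\int(v-u(t_0,x))^2f^n(t_0,x,\mathrm{d}v)\to0$. So the data $f^n(t_0)$ converge to $g=r(t_0)\delta_{u(t_0)}$, which is of size $K$, and they admit conservative solutions on $[0,\tau)$. We apply Proposition \ref{prop_lifespan} on $[x_0-\ell,x_0+\ell]$, where $b-a\leqslant4K$ and $b-\bar a\geqslant d$. It yields
\[
\tau\leqslant\frac4{3\,|\dr_xb(t_0,x_0)|}\sqrt{\frac{4K}d},
\]
which contradicts \eqref{steep}.
\end{proof}

\section{Data without any local solution}\label{sec_local}

Proposition \ref{prop_lifespan} only requires the datum to be cold on a small interval, and it gives a short lifespan if the velocity is steep there. We will use it in the following form.

\begin{lm}\label{lm_block}
Let $\tau>0$, and let $g$ be a datum of size $K$. Assume that $g(x)=\delta_{u(x)}$ on $I=[x_0-\ell,x_0+\ell]$, where $u$ is smooth, $|u|\leqslant1$ and $-u'(x_0)>2\max(1/\tau,13K/\ell)$. If $f_0^n$ converges to $g$, then $f_0^n$ has no conservative solution on $[0,\tau)$ for $n$ large enough.
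\end{lm}

\begin{proof}
Here $a_0=u-2$ and $b_0=u+2$, so the square root in \eqref{lifespan} is at most $\sqrt2$. If a subsequence had solutions on $[0,\tau)$, we would get $\min(\tau,\ell/(13K))\leqslant2/|u'(x_0)|$, which is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Again it is enough to consider conservative solutions.

(1) Let $O_\tau$ be the interior, in $\mathcal E$, of the set of data without a solution on $[0,\tau)$. By Baire's theorem applied to the sets $O_{1/k}$, it suffices to show that $O_\tau$ is dense. Bounded functions with compact support are dense in $\mathcal E$. Let $f_0$ be such a function, of size $K\geqslant2$, and let $I$ be a short interval. We choose $u$ on $I$ as in Lemma \ref{lm_block}. Let $g$ and $g^n$ be equal to $f_0$ outside $I$. For $x\in I$, let $g(x)=\delta_{u(x)}$, and let $g^n(x)$ be the uniform probability density on $[u(x)-1/n,u(x)+1/n]$. The distance from $g^n$ to $f_0$ in $\mathcal E$ is at most $C_K|I|^{1/2}$, so it is enough to check that some $g^n$ belongs to $O_\tau$.

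If this is not the case, there exist $f_0^n\in\mathcal E$, at distance at most $2^{-n}$ from $g^n$, which have solutions on $[0,\tau)$. Their energies are bounded, and $\|f_0^n(x)-g^n(x)\|_{L^1(\R)}\to0$ for a.e.\ $x$. So $f_0^n$ converges to $g$, in contradiction with Lemma \ref{lm_block}.

(2) We first build a single smooth bump. Take $r\in C_c^\infty((-\frac14,\frac14))$ with $0\leqslant r\leqslant1$ and $r=1$ on $I=[-\frac18,\frac18]$. Take a smooth periodic $u$ with $|u|\leqslant1$ which satisfies the assumption of Lemma \ref{lm_block} for $K=2$ and $\tau=1/30$. Mollifying $r\delta_u$ in $v$ at a small enough scale, we obtain a nonnegative $F\in C_c^\infty((-\frac14,\frac14)\times(-2,2))$ of size $2$ which, seen as a datum on $\T$, has no solution on $[0,\tau)$.

Conservative solutions on the line are preserved by translations and by the scalings
\[
f(t,x,v)\mapsto s\,f(st/\varepsilon,x/\varepsilon,v/s),
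\]
under which $Z(\lambda)$ becomes $sZ(\lambda/s)$ and $\rho$ becomes $s^2\rho$. For $k\geqslant2$, let $x_k=2^{-k}$, $s_k=2^{-k^2}$ and $\varepsilon_k=4^{-k}s_k$. With $F$ extended by zero, we define, for $x\in[-\frac12,\frac12]$,
\[
f_0=\sum_{k\geqslant2}F_k,\qquad F_k(x,v)=s_k\,F\Big(\frac{x-x_k}{\varepsilon_k},\frac v{s_k}\Big).
\]
The supports of the $F_k$ are disjoint. Their $C^{0,\alpha}$ norms are $O(s_k^{1-\alpha}4^{k\alpha})$, which is summable for every $\alpha<1$. So $f_0$ has the announced regularity. Moreover $F_k$ is of size $2s_k$, and $f_0$ is of size $2$.

Assume that $f_0$ has a solution $f$ on $[0,T)$. By Corollary \ref{crl_cons}, $\rho$ is bounded and satisfies the continuity equation with $|j|\leqslant6\rho$. By Lemma \ref{lm_level}(1), its support spreads at speed at most $6$. Let $k$ be large, so that $T_k:=4^{-k}\tau<T$. The bump $F_k$ is at a distance of order $2^{-k}$ from the others, so it stays separated from them by fixed intervals of vacuum during $[0,T_k)$. In vacuum, both $Z-\lambda$ and $(Z^2-\lambda^2)/2+\rho$ vanish. Hence, if we replace $f$ by $0$ beyond these intervals, we obtain a conservative solution on $[0,T_k)$ with datum $F_k$.

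For this new solution, the same argument bounds the speed by $6s_k$. It is therefore supported in
\[
|x-x_k|\leqslant\frac{\varepsilon_k}4+6s_kT_k=\Big(\frac14+\frac15\Big)\varepsilon_k<\frac{\varepsilon_k}2 .
\]
We undo the translation and the scaling, and extend the result periodically. Since $s_kT_k/\varepsilon_k=\tau$, this gives a conservative solution on $[0,\tau)$ with datum $F$, a contradiction.
\end{proof}

\end{document}
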